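# Products of projections onto four convex sets need not converge weakly

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amemiya and Ando proved in 1965 that projections onto finitely many closed subspaces of a Hilbert space, applied in any order, produce a weakly convergent sequence. Whether this holds for intersecting closed convex sets has remained open. We show that it fails for one closed convex cone and three mutually orthogonal hyperplanes. Both the number of sets and the number of nonlinear sets are minimal. Weak convergence also fails for the positive cone of $\ell^2$ together with three subspaces, and for three proximity operators. With five sets, the closed convex hull of the iterates can miss the intersection altogether. On the positive side, weak convergence holds whenever each set is used at least once every $O(\log n)$ steps.

## 1. Introduction

Let $C_1,\dots,C_m$ be closed convex subsets of a real Hilbert space with nonempty intersection. We call the points of the intersection *feasible*. An *orbit* is a sequence
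$$x_n=P_{C_{i_n}}x_{n-1}\qquad(n\ge1),$$
where $P_C$ is the metric projection onto $C$ and every index occurs infinitely often. Orbits of other finite families of maps are defined in the same way. This iteration is the basic algorithm for convex feasibility problems.

### Previous results

For subspaces, every orbit converges weakly [1]. Combettes and Reyes [8] studied the iteration for the problem of finding a function with prescribed best linear approximations, and recalled that norm convergence under an arbitrary order was open. It was later disproved by Paszkiewicz [14], and for three subspaces by Kopecká and Müller [11]; see also [12]. For convex sets, Hundal [10] had shown that norm convergence fails with only two sets.

This leaves the following question.

> Does every orbit of projections onto finitely many intersecting closed convex sets converge weakly?

The nonlinear problem was studied by Bruck [7] and by Dye and Reich [9]. Borodin and Kopecká [4, Problem 1] state the question as open, for sets with intersection $\{0\}$. Apart from results that assume compactness or regularity, the main known positive cases are the following:

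- the order is periodic or has bounded gaps [5, 6, 2];
- there are at most three sets [9];
- the sets have a common weak internal point, for instance they are symmetric [9].

Borodin and Kopecká also proved that, in a counterexample with intersection $\{0\}$, no weak cluster point could have maximal norm.

### New results

The answer to the question is no.

**Theorem 1.** *Let $0<\varepsilon<1/2$. In $\ell^2$ there are a closed convex cone $C$ and orthonormal vectors $e_0,e_1,e_2$ such that the hyperplanes $L_a=e_a^\perp$ satisfy*
$$C\cap L_0\cap L_1\cap L_2=\{0\},$$
*and these four sets have an orbit $(x_n)$ with the following properties:*

1. *$\|x_0\|=1$, and $\|x_n-x_0\|<\varepsilon$ for infinitely many $n$;*
2. *a subsequence of $(x_n)$ converges weakly to $0$.*

*In particular, $(x_n)$ does not converge weakly.*

Four sets are necessary by [9], and at least one nonlinear set is necessary by [1]. As explained in [4], projecting onto a cone is a greedy step for the dictionary of unit vectors of its polar cone. So Theorem 1 also gives a negative answer to Problem 2 of [4], on greedy approximation with several dictionaries.

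The failure occurs for standard constraints and algorithms as well.

**Theorem 2.**

*(a) There are closed linear subspaces $U_0,U_1,U_2$ of $\ell^2$ such that the four sets $U_0,U_1,U_2$ and $\ell^2_+=\{x:x\ge0\}$ have an orbit that does not converge weakly.*

*(b) There are three convex functions $F_a$ on $\ell^2$, with 1-Lipschitz gradients and a common minimizer, such that the maps $\mathrm{Id}-\nabla F_a$ have an orbit that does not converge weakly. These maps are proximity operators.*

Part (a) shows that adding nonnegativity to three of the linear constraints considered in [8] can destroy weak convergence.

One might still hope to recover a feasible point by taking a subsequence or by averaging. This hope fails from five sets on.

**Theorem 3.**

*(a) Every orbit for four intersecting closed convex sets has a feasible weak cluster point.*

*(b) In $\ell^2$ there are a closed convex cone and four closed hyperplanes with intersection $\{0\}$, a unit vector $e$, and an orbit with $\langle x_n,e\rangle\ge1/2$ for all $n$.*

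Finally, we extend the classical positive result beyond bounded gaps.

**Theorem 4.** *Let $m$ be arbitrary. Suppose there is $A>0$ such that, for all large $n$, every index occurs among the $i_k$ with $n<k\le n+A\log n$. Then the orbit converges weakly to a feasible point.*

Independent uniformly distributed indices satisfy this hypothesis almost surely. We do not claim that $\log n$ is the optimal rate.

### Method

We construct a path on the unit sphere that returns close to a fixed vector infinitely often and escapes to a new orthogonal direction between returns. Its pieces carry three colours. Each piece is a projection onto a half-space that contains all later pieces of the same colour. The main new ingredient is a small triangular oscillation, introduced in §3.2, which makes this condition compatible with recurrence.

We then encode the half-spaces in one cone by giving them rapidly decreasing strengths. This separation of time scales follows the idea behind the examples of Hundal [10] and Paszkiewicz [14]. Motion along a weakly null curve also goes back to [10]; see [3] for a recent version.

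## 2. Preliminaries and the key proposition

Projections are nonexpansive, and
$$\|P_Cx-y\|^2\le\|x-y\|^2-\|x-P_Cx\|^2\qquad(y\in C).\tag{1}$$
Hence, along an orbit, $\|x_n-y\|$ is nonincreasing for each feasible $y$, and $\sum\|x_n-x_{n-1}\|^2<\infty$. We use two standard consequences.

**(F1)** If $x_{n_k}\rightharpoonup w$, and $C_j$ is used within a bounded number of steps of $n_k$ for infinitely many $k$, then $w\in C_j$.

**(F2)** There is at most one feasible weak cluster point. Indeed, if $y,y'$ are such points, then $\langle x_n,y-y'\rangle$ converges, which forces $\|y-y'\|^2=0$.

All our counterexamples come from the next proposition. Indices $a,b,c$ range over $\mathbb Z_3$.

**Proposition 5.** *Let $0<\kappa<1/8$. There exist:*

- *a separable infinite-dimensional Hilbert space $H$, ordered coordinatewise by an orthonormal basis;*
- *a unit vector $p_0$ and orthonormal vectors $e_a$, for which we put $L_a=e_a^\perp$;*
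- *segments $S_n=[\xi_n,\zeta_n]$, $n\ge1$, in the closed unit ball, with lengths $\ell_n>0$ and directions $u_n=(\xi_n-\zeta_n)/\ell_n$;*
- *colours $c_n\in\mathbb Z_3$, each occurring infinitely often;*

*with the following properties.*

**(S1)** *$S_n\subset L_{c_n}$, and $\langle x,e_a\rangle\ge0$ for all $x\in S_n$ and all $a$.*

**(S2)** *$\langle\zeta_n,u_n\rangle=0$.*

**(S3)** *For each $n$ there is $A_n\ge0$ such that*
$$\langle x,u_n\rangle<A_n\langle x,e_{c_n}\rangle$$
*for every $l>n$ and every $x$ in the relative interior of $S_l$.*

**(S4)** *$\sum_n\|\xi_{n+1}-\zeta_n\|<\kappa$.*

**(S5)** *For infinitely many $n$, $\|\xi_n-p_0\|<\kappa$. For infinitely many $n$, $\xi_n$ is orthogonal to $p_0,e_0,e_1,e_2$.*

**(S6)** *Let $\mathcal K$ be the closed convex cone generated by all the $S_n$ and $e_a$. If $x\in\mathcal K\cap L_0\cap L_1\cap L_2$ and $\langle x,u_n\rangle\le0$ for all $n$, then $x=0$.*

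**(S7)** *There is a nonzero $b^*\ge0$ in $H$ such that $x\ge-b^*$ for all $x\in\bigcup_nS_n$.*

We write $S_n(\tau)=\zeta_n+\tau u_n$ for $0\le\tau\le\ell_n$. By (S2), $\ell_n\le1$. The following lemma shows that it suffices to follow these segments approximately.

**Lemma 6.** *Let $\iota:H\to H'$ be an affine isometry into a Hilbert space. Let $W_n:H'\to H'$ be nonexpansive maps with*
$$\|W_n\iota(\xi_n)-\iota(\zeta_n)\|\le\kappa2^{-n}.\tag{2}$$
*Choose $n_0$ with $\|\xi_{n_0}-p_0\|<\kappa$, and put $X_{n_0}=\iota(p_0)$ and $X_{n+1}=W_nX_n$. Then $\|X_n-X_{n_0}\|<4\kappa$ infinitely often, and $(X_n)$ does not converge weakly.*

*Proof.* By nonexpansiveness, the distance $\|X_n-\iota(\xi_n)\|$ increases by at most $\kappa2^{-n}+\|\xi_{n+1}-\zeta_n\|$ at step $n$. It therefore stays below $3\kappa$, and (S5) gives the first claim. Also by (S5), the quantity $\langle X_n-\iota(0),\iota(p_0)-\iota(0)\rangle$ exceeds $1-4\kappa>1/2$ infinitely often and is below $3\kappa<3/8$ infinitely often. ∎

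## 3. Proof of Proposition 5

Put $\eta=\kappa^2/5$.

### 3.1. A tree

In $G=\ell^2$ define
$$g(t)=e^{-t^2}\Big(\frac{(\sqrt2\,t)^j}{\sqrt{j!}}\Big)_{j\ge0}\qquad(t\ge0).$$
Then $g(t)\ge0$ and $\langle g(s),g(t)\rangle=e^{-(s-t)^2}$. Moreover $g(t)\rightharpoonup0$ as $t\to\infty$. Let $q_0,q_1,\dots$ be orthonormal vectors orthogonal to $G$.

**The trunk.** Choose $h_i>0$, $i\ge0$, with $\sum h_i=\infty$ and $\exp(2\sum h_i^2)<1+\eta$. Put
$$t_i=\sum_{l<i}h_l,\qquad r_i=\exp\Big(2\sum_{l<i}h_l^2\Big),\qquad p_i=r_ig(t_i).$$
Then $\|p_0\|=1$ and $p_i\rightharpoonup0$. Since
$$\frac{\langle p_{i+1},g(t)\rangle}{\langle p_i,g(t)\rangle}=\exp\big(h_i^2+2h_i(t-t_i)\big),$$
we have
$$\langle p_{i+1}-p_i,g(t)\rangle>0\qquad(t\ge t_i).\tag{3}$$
We call the oriented segment $[p_i,p_{i+1}]$ the trunk edge of *level* $i$.

**The branches.** We choose integers $1=I_1<I_2<\cdots$ recursively and attach branch $M$ at $p_{I_M}$.

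Given $I=I_M$, choose an integer $N\ge3$ so large that $\theta=\pi/(2N)$ and $\rho=(\cos\theta)^{-2}$ satisfy
$$\theta<\eta2^{-M},\qquad r_I\rho^N<1+\eta.$$
For $\sigma\ge0$ put
$$p_{M,j}=r_I\rho^j\big(\cos(j\theta)\,g(t_I+j\sigma)+\sin(j\theta)\,q_M\big),\qquad0\le j\le N-1.$$
When $\sigma=0$ we have
$$\langle p_{M,j+1}-p_{M,j},p_{M,l}\rangle>0\qquad(0\le j\le N-2,\ j\le l\le N-1),\tag{4}$$
because the left side is a positive multiple of $\rho\cos((l-j-1)\theta)-\cos((l-j)\theta)$. Fix $\sigma>0$ small enough that (4) still holds.

For fixed $s$, the ratio $\langle g(s+\sigma),g(t)\rangle/\langle g(s),g(t)\rangle$ tends to infinity with $t$. Also, the coefficients $\cos(j\theta)$ are all positive. We can therefore choose $I_{M+1}>I_M$ such that
$$\langle p_{M,j+1}-p_{M,j},g(t)\rangle>0\qquad(0\le j\le N-2,\ t\ge t_{I_{M+1}}).\tag{5}$$
Branch $M$ consists of the edges $[p_{M,j},p_{M,j+1}]$. We give all of them the level $I_{M+1}$.

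*Route $M$* follows the trunk from $p_0$ to $p_{I_M}$ and then follows branch $M$. Levels do not decrease along a route, and each level contains finitely many edges. Every point $x$ of the tree satisfies $\|x\|<1+\eta$ and $\langle p_0,x\rangle>0$.

Say that an edge $E=[p,p']$ *sees* an edge $F$ if $\langle p'-p,x\rangle>0$ for all $x\in F$.

**Lemma 7.** *List the edges of route 1, then those of route 2, and so on. If $F$ occurs at or after an occurrence of $E$, then $E$ sees $F$ or $F$ has lower level than $E$.*

*Proof.* By (3), a trunk edge of route $M$ sees all trunk edges of equal or higher level, and all edges of the branches $M'\ge M$.

By (4), an edge of branch $M$ sees itself and the later edges of that branch. By (5), it sees the trunk edges of level at least $I_{M+1}$, and all edges of the branches $M'>M$. ∎

### 3.2. Triangular oscillations

The edges of lower level are the obstacle to recurrence. We deal with them by a small perturbation.

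Let $V$ be a Hilbert space orthogonal to $G$ and to all $q_M$. Give it an orthonormal basis consisting of vectors $e_a$ and $f_{j,i,a}$, where $0\le j<i$ and $a\in\mathbb Z_3$. Put $\mu_i=2^{-i-2}$ and
$$v_{i,a}=\mu_ie_a+\sum_{l>i}\mu_lf_{i,l,a}-2\sum_{j<i}\mu_j\,(f_{j,i,a}+f_{j,i,a+1}).$$
Then $\|v_{i,a}\|^2\le8\sum_l\mu_l^2<1$. For $j<i$,
$$\langle v_{i,a},v_{j,b}\rangle=\begin{cases}0,&b=a-1,\\-\mu_i\mu_j,&b=a,\\-2\mu_i\mu_j,&b=a+1.\end{cases}\tag{6}$$

Choose positive multiples $N_0<N_1<\cdots$ of $6$ recursively, and put $s_j=N_j^{-2/3}$. Take $N_j$ so large that the following hold.

- **(N1)** $s_j<\eta2^{-j}$, and $s_j<\langle p_0,x\rangle$ for all $x$ on the edges of level $j$.
- **(N2)** $2N_j^{-1/3}<\langle p'-p,x\rangle$ whenever $[p,p']$ sees $F$, both edges have level at most $j$, and $x\in F$.
- **(N3)** $N_j^{1/3}\mu_j\mu_ls_l>8$ for all $l<j$.

This is possible because only finitely many edges are involved at each stage.

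The *nodes* of an edge $[p,p']$ of level $i$ are
$$p+\frac{k}{N_i}(p'-p)+s_iv_{i,k},\qquad0\le k<N_i.$$
The second index of $v_{i,k}$ is read modulo 3 and is called the *type* of the node. On the last edge of each branch we also include $k=N_i$. A node of type $b$ has positive $e_b$-coordinate, and its other two $e$-coordinates vanish.

List $0$ followed by the nodes of route $M$, in order. The last node has norm $R_M\in[1,1+2\eta]$. Dividing the list by $R_M$ gives *walk $M$*:
$$0=w_0^M,\ w_1^M,\ \dots,\ w_{K_M}^M.$$
A step from a node of type $a$ leads to a node of type $a+1$, and we give it colour $a+2$. We give the initial step from $0$ colour $1$.

**Lemma 8.** *Let $d=w_k^M-w_{k-1}^M$ be a step of colour $c$.*

**(W1)** *Both endpoints are orthogonal to $e_c$ and have nonnegative $e$-coordinates.*

**(W2)** *There is $A\ge0$ such that*
$$\langle d+Ae_c,\,w_l^{M'}\rangle>0$$
*whenever $l\ge1$ and either $M'>M$, or $M'=M$ and $l\ge k-1$.*

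**(W3)** *Walk $M$ lies in $G\oplus V\oplus\mathbb Rq_M$, and $\langle d,q_M\rangle\ge0$.*

**(W4)** *$\|w^M_{K_M}\|=1$, $\ \|w^M_{K_M}-q_M\|\le2\eta2^{-M}$, and $\langle w_1^M,p_0\rangle\ge1-2\eta$.*

*Proof.* Properties (W1) and (W3) follow directly from the construction.

For (W4), the last vertex of branch $M$ has norm at least 1 and makes the angle $\theta<\eta2^{-M}$ with $q_M$. The last node differs from this vertex by at most $s_{I_{M+1}}<\eta2^{-M-1}$. The two normalized vectors therefore differ by at most $\eta2^{-M}$. Finally, $\langle w_1^M,p_0\rangle=1/R_M$.

Property (W2) is unaffected by positive scalings, so we prove it before dividing by the numbers $R_M$. Let $x=\bar x+s_jv_{j,b}$ be a node in the stated range, with $\bar x$ on an edge $F$ of level $j$.

For the initial step, $d=p_0+s_0v_{0,0}$. Then (N1) gives $\langle d,x\rangle\ge\langle p_0,\bar x\rangle-s_j>0$, so $A=0$ works.

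Any other step starts at a node of some type $a$ on an edge $E=[p,p']$ of some level $i$. It has the form
$$d=\frac{p'-p}{N_i}+s_{i'}v_{i',a+1}-s_iv_{i,a},\qquad i'\ge i.$$
This formula includes the steps from one edge to the next. There are three cases.

*Case 1: $j\ge i$.* By Lemma 7, $E$ sees $F$. Since $N_is_is_j\le N_j^{-1/3}$, condition (N2) gives
$$N_i\langle d,x\rangle\ge\langle p'-p,\bar x\rangle-2N_is_is_j>0.$$

*Case 2: $j<i$ and $b\in\{a,a+1\}$.* By (6),
$$\langle s_{i'}v_{i',a+1}-s_iv_{i,a},\,v_{j,b}\rangle=\begin{cases}s_i\mu_i\mu_j,&b=a,\\(2s_i\mu_i-s_{i'}\mu_{i'})\mu_j,&b=a+1.\end{cases}$$
Both values are at least $s_i\mu_i\mu_j$. Since $|\langle p'-p,\bar x\rangle|\le8$, condition (N3) gives
$$N_i\langle d,x\rangle\ge-8+N_i^{1/3}\mu_i\mu_js_j>0.$$

*Case 3: $j<i$ and $b=a+2=c$.* There are only finitely many such nodes, and each has $\langle x,e_c\rangle>0$. Choose $A$ so large that $\langle d+Ae_c,x\rangle>0$ for all of them.

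Adding $Ae_c$ preserves the inequalities of Cases 1 and 2, so (W2) follows. ∎

### 3.3. Moving the walks to the unit sphere

By (W1) and (W2), each step satisfies $\langle d,w^M_{k-1}\rangle\ge0$ and $\langle d,w^M_k\rangle>0$. The norm thus increases strictly along each walk, whereas projections onto cones cannot increase it. We compensate by supplying each increase from a separate coordinate.

Put
$$\gamma_k^M=\big(\|w_k^M\|^2-\|w_{k-1}^M\|^2\big)^{1/2}>0,$$
so that $\sum_k(\gamma_k^M)^2=1$. Let $Y_M$ be a Euclidean space with orthonormal basis $y_1^M,\dots,y_{K_M}^M$, and set
$$H=G\oplus V\oplus\bigoplus_{M\ge1}Y_M.$$
We order $H$ by the union of the given bases.

So far we have used only that the vectors $q_M$ are orthonormal and orthogonal to $G\oplus V$. We may therefore identify
$$q_{M-1}=\sum_k\gamma_k^My_k^M\in Y_M.$$
Walk $M$ then lies in $G\oplus V\oplus Y_{M+1}$, and so it is orthogonal to $Y_M$. The points
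$$z_k^M=w_k^M+\sum_{l>k}\gamma_l^My_l^M$$
are unit vectors, with $z_0^M=q_{M-1}$ and $z^M_{K_M}=w^M_{K_M}$.

Fix a step $d=w_k-w_{k-1}$ of colour $c$, dropping the superscript $M$. Put
$$\hat d=d/\|d\|,\qquad\omega(\theta)=\cos\theta\,\hat d+\sin\theta\,y_k.$$
The numbers $\alpha=\langle w_{k-1},\hat d\rangle$ and $\beta=\langle w_k,\hat d\rangle$ satisfy $0\le\alpha<\beta\le1$ and $\alpha^2+\gamma_k^2=\beta^2$. Hence there are $\varphi\in(0,\pi/2]$ and a vector $z^\perp$, orthogonal to $\hat d$ and $y_k$, such that
$$z_{k-1}=z^\perp+\beta\omega(\varphi),\qquad z_k=z^\perp+\beta\omega(0).$$

Take an even integer $J\ge2$, depending on the step, and put $\theta_j=(1-j/J)\varphi$. For $1\le j\le J-1$ form a segment of colour $c$ with endpoints
$$\xi=z^\perp+\beta\omega(\theta_{j-1}),\qquad\zeta=z^\perp+\beta\cos(\varphi/J)\,\omega(\theta_j).$$
Then $\xi-\zeta=\beta\sin(\varphi/J)\,u$, where
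$$u=\omega'(\theta_j)=-\sin\theta_j\,\hat d+\cos\theta_j\,y_k,\qquad0<\theta_j<\pi/2.\tag{7}$$

The first of these segments starts at $z_{k-1}$. The gaps between consecutive segments, together with the final gap to $z_k$, total at most
$$J\big(1-\cos(\varphi/J)\big)+\varphi/J.$$
Choose the integers $J$ so large that these quantities sum to less than $\eta$ over all steps of all walks. Enumerate the segments as $S_1,S_2,\dots$ in the lexicographic order of $(M,k,j)$.

Along each segment the $\hat d$-coordinate increases strictly and stays in $[\alpha,\beta]$. Consequently, every relative interior point of a segment belonging to step $(M,k)$ has the form
$$x=(1-t)w_{k-1}^M+tw_k^M+\sum_{l\ge k}\lambda_ly_l^M,\qquad0<t\le1,\quad\lambda_l\ge0.\tag{8}$$

### 3.4. Verification of (S1)–(S7)

The segments lie in the unit ball, and each colour occurs in every walk.

**(S1) and (S2).** The first follows from (W1) and (8). The second follows from $\omega(\theta)\perp\omega'(\theta)$.

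**(S3).** Let $S_n$ correspond to $(M,k,j)$, with step $d$, colour $c$, and the constant $A$ from (W2). Let $x$ be a relative interior point of a later segment.

Suppose first that this segment belongs to the same step and has index $j'>j$. Then $x-z^\perp$ is a combination of $\omega(\theta_{j'-1})$ and $\omega(\theta_{j'})$ with positive coefficients. Since $\langle\omega(\theta),u_n\rangle=\sin(\theta-\theta_j)$, we get $\langle x,u_n\rangle<0$.

Suppose instead that the segment belongs to a later step $(M',k')$, and write $x$ as in (8) for that step. Then $x\perp y_k^M$. By (W3) and $q_M\ge0$, every vector $y_l^{M'}$ has nonnegative inner product with $d+Ae_c$. Together with (W2), this gives $\langle x,d+Ae_c\rangle>0$. By (7),
$$\langle x,u_n\rangle=-\frac{\sin\theta_j}{\|d\|}\langle x,d\rangle<\frac{A\sin\theta_j}{\|d\|}\langle x,e_c\rangle.$$
So $A_n=A\sin\theta_j/\|d\|$ works in both situations.

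**(S4).** The gaps within steps contribute less than $\eta$. By (W4), the gaps between walks contribute at most $2\eta$. Finally, $3\eta<\kappa$.

**(S5).** For each $M$, both $z_0^M=q_{M-1}$ and $z_1^M$ are initial points of segments. The first is orthogonal to $p_0$ and to the $e_a$. The second is a unit vector with $\langle z_1^M,p_0\rangle\ge1-2\eta$, so $\|z_1^M-p_0\|\le2\sqrt\eta<\kappa$.

**(S6).** Let $x$ satisfy the hypotheses. Its coordinates in $G$ and in each $Y_M$ are nonnegative, because this is true of the generators of $\mathcal K$. From (7) and $\langle x,u_n\rangle\le0$ we then obtain $\langle x,d\rangle\ge0$ for every step $d$.

Thus $\langle x,\cdot\rangle$ is nondecreasing along the infinite sequence consisting of $0$ and then all the trunk nodes. That sequence is weakly null, so $x$ is orthogonal to every trunk node.

Comparing the nodes $k=0$ and $k=3$ of a trunk edge gives $\langle x,p_{i+1}-p_i\rangle=0$. As $p_i\rightharpoonup0$, it follows that $x\perp p_i$ for all $i$, and then that $x\perp v_{i,a}$ for all $i,a$. All the $G$-coordinates of $p_1$ are positive, so $x\perp G$.

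Next, $z^M_{k-1}-z^M_k$ is a positive multiple of $\omega'(\varphi/2)$, which is one of the $u_n$ because $J$ is even. Summing over $k$ gives
$$0\le\langle x,q_{M-1}\rangle\le\langle x,w^M_{K_M}\rangle=\langle w^M_{K_M},q_M\rangle\langle x,q_M\rangle\le\langle x,q_M\rangle.$$
Since $q_M\rightharpoonup0$, all these numbers vanish. The coefficients $\gamma_k^M$ are positive, so $x\perp Y_M$ for every $M$. Now $x$ is orthogonal to every generator of $\mathcal K$. As $x\in\mathcal K$, we conclude that $x=0$.

**(S7).** Only the $V$-component of a point of $S_n$ can have negative coordinates. This component is a convex combination of $0$ and vectors $s_iv_{i,a}$. Take $b^*=\sum_{i,a}s_i|v_{i,a}|$, with coordinatewise absolute values. The series converges by (N1).

This proves Proposition 5. ∎

## 4. Proof of Theorem 1

Apply Proposition 5 with $\kappa=\varepsilon/4$, and put $\kappa_n=\kappa2^{-n-1}$. For numbers $1/4>\delta_1>\delta_2>\dots>0$ to be chosen, define
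$$H_n=\{x:\delta_n\langle x,u_n\rangle\le\langle x,e_{c_n}\rangle\},\qquad C=\mathcal K\cap\bigcap_{n\ge1}H_n.$$
Then $C$ is a closed convex cone, and (S6) gives $C\cap L_0\cap L_1\cap L_2=\{0\}$.

**Choice of the parameters.** Fix $0<\tau_n<\min(\ell_n,\kappa_n)/3$, and let $\Theta_n=[\tau_n,\ell_n-\tau_n]$. Once $\delta_n$ is chosen, let $\nu_n\ge1$ be the least integer such that
$$(\ell_n-\tau_n)(1+\delta_n^2)^{-\nu_n}\le2\tau_n.$$
Then $(\ell_n-\tau_n)(1+\delta_n^2)^{-\nu}\in\Theta_n$ for $0\le\nu\le\nu_n$.

We choose $\delta_n$ recursively, so small that:

1. $\delta_nA_n\le1$;
2. $S_n(\tau)+\delta_n\tau e_{c_n}\in H_l$ for all $l<n$ and all $\tau\in\Theta_n$;
3. $4\nu_{n-1}\sqrt{\delta_n}<\kappa_{n-1}$, if $n\ge2$.

Condition 2 can be met because, by (S1), (S3) and $\delta_lA_l\le1$, the compact set $S_n(\Theta_n)$ lies in the interior of each of $H_1,\dots,H_{n-1}$.

**One pair of projections.** Fix $n$ and write $c=c_n$. Suppose that $\tau$ and $\tau'=\tau/(1+\delta_n^2)$ both belong to $\Theta_n$, and let $x=S_n(\tau)$. We have $u_n\perp e_c$, $x\perp e_c$, and $\langle x,u_n\rangle=\tau$. Therefore
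$$p:=P_{H_n}x=x-\delta_n\tau'(\delta_nu_n-e_c)=S_n(\tau')+\delta_n\tau'e_c.$$
This point belongs to $\mathcal K\cap H_1\cap\dots\cap H_n$. It satisfies $\|p\|\le1$ and $\|x-p\|\le1$.

Let $\bar e=e_0+e_1+e_2\in\mathcal K$. For every $l$,
$$\langle\bar e,\,e_{c_l}-\delta_lu_l\rangle\ge1-\sqrt3/4>1/2.$$
For $l>n$ we also have $\langle p,\,e_{c_l}-\delta_lu_l\rangle\ge-\delta_{n+1}$. It follows that $p+2\delta_{n+1}\bar e\in C$, and hence
$$\|x-P_Cx\|\le\|x-p\|+4\delta_{n+1}.$$
Since $P_Cx\in H_n$, inequality (1) applied to $H_n$ gives
$$\|P_Cx-p\|^2\le\|x-P_Cx\|^2-\|x-p\|^2\le12\delta_{n+1}.$$
As $P_{L_c}p=S_n(\tau')$, we obtain
$$\|P_{L_c}P_C\,S_n(\tau)-S_n(\tau')\|\le4\sqrt{\delta_{n+1}}.\tag{9}$$

**The orbit.** Put $W_n=(P_{L_{c_n}}P_C)^{\nu_n}$. Iterating (9) from $\tau=\ell_n-\tau_n$ and using nonexpansiveness gives
$$\|W_n\xi_n-\zeta_n\|\le\tau_n+4\nu_n\sqrt{\delta_{n+1}}+2\tau_n<\kappa2^{-n}.$$
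Whenever $\xi_n\in L_0\cap L_1\cap L_2$, replace $W_n$ by $W_nP_{L_0}P_{L_1}P_{L_2}$. This does not change the estimate, and by (S5) it happens infinitely often.

Apply Lemma 6 with $\iota=\mathrm{Id}$, and expand each $W_n$ into its factors. This gives an orbit with $x_0=p_0$ and $\|x_n-x_0\|<4\kappa=\varepsilon$ infinitely often.

The orbit uses all four sets in four consecutive steps infinitely often. By (F1), every weak cluster point along these times is feasible, and so equals $0$. The corresponding bounded subsequence therefore converges weakly to $0$. ∎

## 5. Proof of Theorem 2

Apply Proposition 5 with any $\kappa\in(0,1/8)$, and again put $\kappa_n=\kappa2^{-n-1}$. Let $\psi_n=u_n-A_ne_{c_n}$. By (S1)–(S3) and continuity,
$$P_{L_{c_n}}\psi_n=u_n,\qquad\langle S_n(\tau),\psi_n\rangle=\tau,\qquad\langle S_n(\tau),\psi_l\rangle\le0\quad(l<n).$$
Write $t_+=\max(t,0)$. For new weights $\delta_n>0$ with $\sum\delta_n\|\psi_n\|^2<1$, define
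$$T_ax=P_{L_a}\Big(x-\sum_n\delta_n\langle x,\psi_n\rangle_+\psi_n\Big),\qquad T_a'x=x-\sum_{n:\,c_n=a}\delta_n\langle x,u_n\rangle_+u_n.$$

Let $T$ be either $T_{c_n}$ or $T'_{c_n}$. At the point $S_n(\tau)$, all terms with index below $n$ vanish. Since $\|\psi_l\|\ge1$,
$$\big\|T\,S_n(\tau)-S_n((1-\delta_n)\tau)\big\|\le\rho_n:=\sum_{l>n}\delta_l\|\psi_l\|^2.\tag{10}$$

Choose the weights recursively. After $\delta_n$ is chosen, take $\nu_n\ge1$ with $(1-\delta_n)^{\nu_n}<\kappa_n$. Then require $\delta_l\|\psi_l\|^2<2^{-l}\kappa_n/\nu_n$ for all $l>n$. This gives $\nu_n\rho_n<\kappa_n$.

With these choices, if a nonexpansive map satisfies (10) for $0\le\tau\le\ell_n$, then its $\nu_n$-th power satisfies (2). The same holds for an isometric copy of the segments.

**Part (b).** We have $T_a'=\mathrm{Id}-\nabla F_a$, where
$$F_a(x)=\frac12\sum_{n:\,c_n=a}\delta_n\langle x,u_n\rangle_+^2.$$
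This function is convex, is minimized at $0$, and has a 1-Lipschitz gradient.

The map $T_a'$ is a convex combination of the identity and of projections onto half-spaces, so it is nonexpansive. It is also the gradient of the convex function $\frac12\|\cdot\|^2-F_a$. By Moreau's theorem [13], a nonexpansive gradient of a convex function is a proximity operator. Lemma 6, with $W_n=(T'_{c_n})^{\nu_n}$, gives the required orbit.

**Part (a).** The operator $B=\sum_n\delta_n\langle\cdot,\psi_n\rangle\psi_n$ is positive and has trace less than 1. Put $Q=(\mathrm{Id}-B)^{1/2}$. Since $0\le\mathrm{Id}-Q\le B$ as quadratic forms, we can write
$$\mathrm{Id}-Q=\sum_j\lambda_j\langle\cdot,\phi_j\rangle\phi_j,$$
with orthonormal $\phi_j$, $\lambda_j\ge0$, and $\sum\lambda_j<1$. By (S7), for $x\in\bigcup S_n$ we have, coordinatewise,
$$Qx\ge-b^*-\sum_j\lambda_j|\phi_j|=-\Lambda\hat b,$$
where $\Lambda>0$ and $\hat b\ge0$ is a unit vector.

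Define an orthogonal map of $H\oplus\mathbb R$ by
$$O(z,t)=\Big(z-\langle z,\hat b\rangle\hat b+\frac{t+\langle z,\hat b\rangle}{\sqrt2}\,\hat b,\ \ \frac{t-\langle z,\hat b\rangle}{\sqrt2}\Big).$$
With $R=\sqrt2(\Lambda+2)$, we have $O(Qx,R)\ge0$ for every $x\in\bigcup S_n$.

Identify $H'=H\oplus\mathbb R\oplus\ell^2$ with $\ell^2$ through its coordinates. The linear map
$$\mathcal J(x,t)=\Big(O(Qx,t),\ \big(-\sqrt{\delta_n}\,\langle x,\psi_n\rangle\big)_n\Big)$$
is an isometry from $H\oplus\mathbb R$ into $H'$, because $Q^2+B=\mathrm{Id}$. Put $U_a=\mathcal J(L_a\oplus\mathbb R)$. Then
$$P_{U_a}=\mathcal J\,(P_{L_a}\oplus1)\,\mathcal J^*.$$

The projection $P_+$ onto the positive cone takes coordinatewise positive parts. Hence, for $x\in\bigcup S_n$,
$$P_+\mathcal J(x,R)=\mathcal J(x,R)+\Big(0,\ \big(\sqrt{\delta_n}\,\langle x,\psi_n\rangle_+\big)_n\Big).$$
Applying $P_{U_a}$ gives
$$P_{U_a}P_+\,\mathcal J(x,R)=\mathcal J(T_ax,R).$$
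Thus the nonexpansive map $P_{U_{c_n}}P_+$ satisfies (10) for the image of $S_n$ under the affine isometry $\iota(x)=\mathcal J(x,R)$. Lemma 6, with $W_n=(P_{U_{c_n}}P_+)^{\nu_n}$, completes the proof. ∎

## 6. Proof of Theorem 3

**Part (a).** The comparison of cluster points below is taken from [4, Theorem 1]; we add a compactness step.

Translate so that $0$ is feasible. Then $\|x_n\|$ converges. Delete immediate repetitions of an index, which does not change the set $W$ of weak cluster points. The orbit is bounded and spans a separable subspace, so $W$ is weakly compact.

Let $W_3$ consist of the points of $W$ that lie in at least three of the sets. Three distinct consecutive indices occur infinitely often, since otherwise the order would eventually alternate between two indices. By (F1), $W_3$ is nonempty. Put $\rho=\sup_{w\in W_3}\|w\|$. We claim that
$$\operatorname{dist}(w,C_j)^2\le\rho^2-\|w\|^2\qquad(w\in W_3,\ 1\le j\le4).\tag{11}$$

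We may assume $w\notin C_j$, so that $w$ lies in the other three sets. Let $x_{n_k}\rightharpoonup w$, and let $m_k$ be the first time after $n_k$ at which $C_j$ is used. By (F1), $m_k-n_k\to\infty$. The indices at the times $m_k-2$, $m_k-1$, $m_k$ are therefore distinct for large $k$. Passing to a subsequence, we get
$$x_{m_k-1}\rightharpoonup w'\in W_3\cap C_j.$$
All projections strictly between the times $n_k$ and $m_k$ fix $w$, so $\|x_{m_k-1}-w\|\le\|x_{n_k}-w\|$. Squaring and taking limits gives $\langle w',w\rangle\ge\|w\|^2$. Hence $\|w-w'\|^2\le\|w'\|^2-\|w\|^2$, which proves (11).

Now take a weakly convergent sequence in $W_3$ whose norms tend to $\rho$. Its limit belongs to $W$, and by (11) it belongs to every $C_j$.

**Part (b).** Take the sets and the orbit of Theorem 1. The numbers $\langle x_n,x_0\rangle$ exceed $1/2$ infinitely often, have $0$ as a cluster value, and have increments tending to zero. We can therefore choose $n_1<n_2<\cdots$ with
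$$\sum_k\big|2\langle x_{n_k},x_0\rangle-1\big|<\frac12.$$
In $\ell^2\oplus\mathbb R$, consider the cone $C\times\mathbb R$, the three hyperplanes $L_a\times\mathbb R$, and the hyperplane
$$L=\{(x,t):t=2\langle x,x_0\rangle\}.$$
Their intersection is $\{0\}$.

Start at $(x_0,1)$, follow the original order, and insert $P_L$ after each time $n_k$. The distance from $(x_{n_k},1)$ to $L$ is at most $|2\langle x_{n_k},x_0\rangle-1|$. By nonexpansiveness, each point of the new orbit lies within $1/2$ of the corresponding point $(x_n,1)$. Take $e=(0,1)$. ∎

## 7. Proof of Theorem 4

Put $D(x)=\max_i\operatorname{dist}(x,C_i)$ and $\Delta_l=\|x_l-x_{l-1}\|$. For any closed convex set $C$ and any points $x,y$,
$$\begin{aligned}\|P_Cx-y\|^2&=\|x-y\|^2-\|x-P_Cx\|^2+2\langle x-P_Cx,\,y-P_Cx\rangle\\&\le\|x-y\|^2+2\|x-P_Cx\|\operatorname{dist}(y,C).\end{aligned}$$
Here we used $\langle x-P_Cx,\,P_Cy-P_Cx\rangle\le0$. Taking $y=x_k$ and summing along the orbit gives
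$$\|x_n-x_k\|^2\le2D(x_k)\sum_{k<l\le n}\Delta_l\qquad(k<n).\tag{12}$$

Fix a large $n$, and put $h=\lceil A\log n\rceil$ and $J=\lfloor n/(2h)\rfloor$. For $1\le j\le J$ let
$$\lambda_j=\sum_{n-jh<l\le n-(j-1)h}\Delta_l,\qquad\Lambda_j=\lambda_1+\dots+\lambda_j.$$
Every set is used in each of these windows, so $D(x_{n-jh})\le\lambda_j$. Since $D$ is 1-Lipschitz, (12) yields
$$D(x_n)^2\le\Big(\lambda_j+\sqrt{2\lambda_j\Lambda_j}\Big)^2\le6\lambda_j\Lambda_j.$$

Divide by $j$ and sum. The Cauchy–Schwarz inequality and Hardy's inequality $\sum(\Lambda_j/j)^2\le4\sum\lambda_j^2$ give
$$D(x_n)^2\log J\le6\sum_{j\le J}\lambda_j\frac{\Lambda_j}{j}\le12\sum_{j\le J}\lambda_j^2\le12h\sum_{l>n/2}\Delta_l^2.$$
The ratio $h/\log J$ is bounded for large $n$, and $\sum\Delta_l^2<\infty$. Hence $D(x_n)\to0$. Every weak cluster point is therefore feasible, and (F2) shows that the bounded sequence $(x_n)$ converges weakly. ∎
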